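\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Prop}[Theo]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ov}{\overline}
\begin{document}
\title{Large character sums and zeros of $L$-functions to varying moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $D(\chi)=\sum_{n\leq M}a_n\chi(n)$, where $|a_n|\leq 1$ and $M\leq Q$. If the large sieve
\[
\sum_{q\leq Q}\ \sideset{}{^*}\sum_{\chi\bmod q}\Big|\sum_{n\leq N}b_n\chi(n)\Big|^2
\leq (N+Q^2)\sum_{n\leq N}|b_n|^2
\]
is applied to $D^2$, it shows that the number $R$ of primitive characters of conductor at most $Q$ with $|D(\chi)|\geq M^\sigma$ satisfies
\begin{equation}\label{LS}
R\ll_\epsilon Q^{2+\epsilon}M^{2-4\sigma}.
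\end{equation}
This should be far from the truth, but inequalities of Hal\'asz type improve on it only for $\sigma>3/4$. The case $M=Q^{8/9}$, $\sigma=3/4$ is the bottleneck in the density problem for this family. Let $\cN(\sigma,Q,T)$ count the zeros $\beta+i\gamma$ with $\beta\geq\sigma$, $|\gamma|\leq T$ of all $L(s,\chi)$ with $\chi$ primitive of conductor at most $Q$. Building on work of Huxley \cite{Hux}, Heath-Brown \cite{HB1} proved the following.

\begin{Theo}[Heath-Brown]\label{Old}
For $Q,T\geq 1$ and $1/2\leq\sigma\leq 1$ we have
\[
\cN(\sigma,Q,T)\ll_\epsilon (Q^2T^{6/5})^{\frac{20}{9}(1-\sigma)+\epsilon}.
\]
\end{Theo}

The density hypothesis asks for the exponent $2$. No exponent below $20/9$ seems to have been found in the $Q$-aspect since 1979; see \cite{LL} for a recent use of Theorem \ref{Old}. Guth and Maynard \cite{GM} passed the threshold $3/4$ for the zeta function, and Chen, Gupta and Li \cite{CGL} did so for a single modulus. They obtained the exponents $30/13$ and $7/3$, respectively. Their results do not cover varying moduli. One obstacle there is that the real characters, tested against the squares, have a Gram matrix whose norm is as large as Hal\'asz's method allows.

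The same exponent governs the sums $\pi(x,\chi)=\sum_{p\leq x}\chi(p)$. Motohashi conjectured that for $x>Q^{2+\epsilon}$
\begin{equation}\label{Mot}
\sum_{q\leq Q}\ \sideset{}{^*}\sum_{\chi\bmod q}|\pi(x,\chi)|^2
\leq\frac{(2+o(1))x^2}{\log x\,\log(x/Q^{1/2})},
\end{equation}
see \cite{SP}. In that paper Schlage-Puchta combined Selberg's sieve with Hal\'asz's method to prove \eqref{Mot} in this range up to a factor depending on $\epsilon$.

In this paper we pass the threshold $3/4$ for the full family of primitive characters, and lower the exponent $20/9$.

\begin{Theo}\label{Density}
For $Q,T\geq 1$ and $1/2\leq\sigma\leq 1$ we have
\[
\cN(\sigma,Q,T)\ll_\epsilon T\,(Q^2T^2)^{\frac{11}{5}(1-\sigma)+\epsilon}.
\]
\end{Theo}

The gain is in the $Q$-aspect only, and we have not optimized the dependence on $T$. It comes from the following large values estimate.

\begin{Theo}\label{Large}
Let $Q^{7/8}\leq M\leq Q$, $1/2\leq\sigma\leq 1$ and $|a_n|\leq 1$. The number $R$ of primitive characters of conductor at most $Q$ with $|D(\chi)|\geq M^\sigma$ satisfies
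\[
R\ll_\epsilon Q^\epsilon\Big(Q+Q^{\frac{29}{16}}M^{\frac{47}{16}-5\sigma}
+Q^2M^{\frac{31}{9}-6\sigma}+Q^{\frac45}M^{\frac{24}{5}-6\sigma}\Big).
\]
\end{Theo}

For $M=Q^{8/9}$ this beats \eqref{LS} as soon as $\sigma>93/128=0.726\ldots$. For primes we deduce a power saving.

\begin{Cor}\label{Primes}
Let $\epsilon>0$ and $0<\theta<1/2$. There is some $c>0$ such that for $x>Q^{11/5+\epsilon}$ we have
\[
\sum_\chi|\pi(x,\chi)|^2\ll_{\epsilon,\theta} x^{2-c},
\]
where $\chi$ runs over the nonprincipal primitive characters of conductor at most $Q$ for which $L(s,\chi)\neq 0$ in the region $\Re s>1-\theta$, $|\Im s|\leq x^\theta$.
\end{Cor}

By Theorem \ref{Density} only $O(x^{6\theta})$ characters are left out. If one admits the zero-free half-plane $\Re s>7/8$ of the preprint \cite{OAI}, which is used nowhere in our proofs, then for $\theta=1/8$ no nonprincipal character is left out. The left-hand side of \eqref{Mot} is then $\pi(x)^2+O(x^{2-c})$ for $x>Q^{11/5+\epsilon}$, where Theorem \ref{Old} would require $x>Q^{20/9+\epsilon}$. We do not reach the conjectured exponent $2$.

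The idea of the proof is as follows. After Poisson summation, the inner product of $\chi\bmod q$ and $\chi'\bmod q'$ becomes an inner product of short vectors, multiplied by $\chi(q')\ov{\chi'}(q)$. This is the factor which Heath-Brown \cite{HB3} evaluates by reciprocity for real characters. We use its oscillation instead. The characters modulo $q'$ at which $D$ is large span a space of small dimension. Because $\chi(q')$ oscillates, the contributions of the other moduli are spread evenly over all directions, and so they have small projections to this space. This is Proposition \ref{Rank}. It needs many different moduli, and Proposition \ref{Sparse} treats the opposite case.

We write $U\lesssim V$ if $U\ll_\epsilon Q^\epsilon V$ for every $\epsilon>0$, and $n\sim N$ for $N/2<n\leq N$. We assume that $Q$ is large, and that all lengths and moduli are at most $Q^{O(1)}$. Fix an even Schwartz function $w\geq 0$ with $w\geq 1$ on $[-1,1]$, whose Fourier transform $\hat w$ is supported in $[-1,1]$. For a character $\eta$, $L>0$ and $K\geq 1$ put
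\[
G_L(\eta)=\sum_{n\in\Z}w(n/L)\eta(n),\qquad
Z_K(\eta)=1+\int_{-\infty}^\infty\Big|\sum_{h\leq K}\frac{\eta(h)}{h^{1/2+it}}\Big|\frac{dt}{1+t^2}.
\]
Our first two lemmas are known in substance. The first is the reflection principle of Huxley \cite{Hux} and Jutila \cite{Jut}.

\begin{Lem}\label{Reflect}
Let $\eta$ be a nonprincipal character modulo $k$. If $K\geq k/L$, or if $K\geq LQ^\epsilon$ for some fixed $\epsilon>0$, then $G_L(\eta)\lesssim\sqrt L\,Z_K(\eta)$.
\end{Lem}
{\em Proof:}
For $v=w$ or $v=\hat w$ and any $y>0$, Mellin inversion on the line $\Re s=1/2$ gives
\begin{equation}\label{Mellin}
\sum_{h\leq K}v(h/y)\eta(h)\ll\sqrt y\,Z_K(\eta).
\end{equation}
If $K\geq LQ^\epsilon$, the terms $|n|>K$ contribute $O(\sqrt L)$ to $G_L(\eta)$, and we are done. Now let $K\geq k/L$, and let $\eta^*\bmod f$ be the primitive character inducing $\eta$. By M\"obius inversion and Poisson summation,
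\[
|G_L(\eta)|\leq\sum_{lf|k}|G_{L/l}(\eta^*)|
=\sum_{lf|k}\frac{L}{l\sqrt f}\Big|\sum_{h\neq 0}\hat w\Big(\frac{hL}{lf}\Big)\eta^*(h)\Big|.
\]
Write $|h|=l'h'$, where $l'\leq K$ is composed of primes dividing $k$, and $(h',k)=1$. There are $\lesssim 1$ choices for $l$ and $l'$. To the sum over $h'$ we apply \eqref{Mellin} with $y=lf/(Ll')\leq K$, and the claim follows. \qed

Call a set $W$ of $R$ characters {\em $X$-separated} if their moduli are at most $X$, and for distinct $\chi,\chi'\in W$ the character $\chi\ov{\chi'}$ is nonprincipal to a modulus at most $X$. For $L\geq 1$ put
\[
k_L(\chi,\chi')=\Big|\sum_{n\leq L}\frac{\chi\ov{\chi'}(n)}{\sqrt n}\Big|^2,\qquad
s(L)=s_W(L)=\sum_{\chi,\chi'\in W}k_L(\chi,\chi').
\]
The identity
\begin{equation}\label{Major}
\sum_{\chi,\chi'\in W}\Big|\sum_n b_n\chi\ov{\chi'}(n)\Big|^2
=\sum_{n,n'}b_n\ov{b_{n'}}\Big|\sum_{\chi\in W}\chi(n)\ov\chi(n')\Big|^2
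\end{equation}
shows that the left-hand side does not decrease if the $b_n$ are replaced by majorants of $|b_n|$. Hence $s$ is nondecreasing, $s(L)\geq s(1)=R^2$, and
\begin{equation}\label{Prod}
\sum_{\chi,\chi'\in W}Z_K(\chi\ov{\chi'})^2\ll s(K),\qquad
\sum_{\chi,\chi'\in W}k_L(\chi,\chi')k_{L'}(\chi,\chi')\lesssim s(LL').
\end{equation}
The next lemma is the version for characters of Heath-Brown's estimate for double zeta sums \cite{HB2}, and we follow his argument.

\begin{Lem}[Heath-Brown]\label{Double}
\begin{enumerate}
\item If $W$ is $X$-separated and $1\leq L\leq X$, then $s(L)\lesssim RL+s(X/L)$.
\item If $W$ consists of primitive characters of conductor at most $F$, then $s(F)\lesssim R^2+R^{5/4}F$.
\end{enumerate}
\end{Lem}
{\em Proof:}
Let $S(x)$ denote \eqref{Major} with $b_n=1$ for $1\leq n\leq x$ and $b_n=0$ otherwise. By dyadic subdivision, $s(L)\lesssim S(x)/x$ for some $x\in[1,L]$. Put $y=LQ^\epsilon$. For any $\chi,\chi'$, at least half of the primes $p\leq y/x$ satisfy $|\chi\ov{\chi'}(p)|=1$. Therefore
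\[
\frac yx S(x)\lesssim\sum_{p\leq y/x}\ \sum_{n,n'\leq x}\Big|\sum_\chi\chi(pn)\ov\chi(pn')\Big|^2
\lesssim S(y)\leq\sum_{\chi,\chi'}|G_y(\chi\ov{\chi'})|^2.
\]
The terms $\chi=\chi'$ give $O(Ry^2)$. By Lemma \ref{Reflect} and \eqref{Prod} the others give $\lesssim y\,s(X/L)$. This proves the first assertion.

For the second take $X=F^2\geq R$ and $L=R^{1/4}F$. By \eqref{Prod} and Cauchy's inequality we have $s(x)\lesssim R\,s(x^2)^{1/2}$. Using the first assertion twice, we get
\[
s(F)\leq s(L)\lesssim RL+R\,s(X^2/L^2)^{1/2}
\lesssim R^{5/4}F+R\,s(\sqrt R)^{1/2}.
\]
Since $s(\sqrt R)\leq s(F)$, the claim follows. \qed

For short sums we need a sharper bound. It comes from the observation that $s$ is supermultiplicative on a suitable subset of $W$.

\begin{Prop}\label{Short}
Let $W$ be $X$-separated, let $j\geq 1$ be a fixed integer, and let $H\geq 1$ satisfy $H^{2j-1}\leq X$. Then
\[
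s(H)\lesssim R^2+R^{2-1/j}(XH)^{1/(2j)}.
\]
\end{Prop}
{\em Proof:}
Choose a nonempty subset $W'\subseteq W$ for which $\Delta=s_{W'}(H)/|W'|$ is maximal, and put $R'=|W'|$. Then $s_W(H)\leq R\Delta$, so it suffices to bound $\Delta$. From now on $s$ and all sums refer to $W'$. By maximality, removing one character lowers $s(H)$ by at least $\Delta$. Hence
\[
\sum_{\chi'}k_H(\chi,\chi')\geq\Delta/2\qquad\text{for all }\chi\in W'.
\]
We have $k_L(\chi,\chi')=\langle u_\chi,u_{\chi'}\rangle$, where $u_\chi=(\chi(n)\ov\chi(n')(nn')^{-1/4})_{n,n'\leq L}$. In the same way $k_H(\chi,\chi')=\langle v_\chi,v_{\chi'}\rangle$. Put $U=\sum u_\chi$ and $V=\sum v_\chi$. Then $\langle u_\chi,U\rangle\geq 0$ and $\langle v_\chi,V\rangle\geq\Delta/2$. By \eqref{Prod}, and by testing against $U\otimes V$, we find for every $L\geq 1$ that
\[
s(LH)\gtrsim\Big\|\sum_\chi u_\chi\otimes v_\chi\Big\|^2
\geq\frac{\big(\sum_\chi\langle u_\chi,U\rangle\langle v_\chi,V\rangle\big)^2}{\|U\|^2\|V\|^2}
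\geq\frac{\Delta}{4R'}\,s(L).
\]
Take $L=(X/H)^{1/2}$. Since $L\geq H^{j-1}$, iteration gives $s(L)\gtrsim R'^2(\Delta/R')^{j-1}$. Since $X/(LH)=L$, Lemma \ref{Double} gives
\[
\frac{\Delta}{R'}\,s(L)\lesssim R'(XH)^{1/2}+s(L).
\]
Thus either $\Delta\lesssim R'$, or $\Delta^j\lesssim R'^{\,j-1}(XH)^{1/2}$. \qed

From now on let $N\leq Q^2$ and $H=Q^2/N$. For a set $W$ of $R$ primitive characters of conductor at most $Q$ define
\[
\cG(W)=\max_{|c_\chi|\leq 1}\sum_{n\in\Z}w(n/N)\Big|\sum_{\chi\in W}c_\chi\chi(n)\Big|^2
=\max_{|c_\chi|\leq 1}\sum_{\chi,\chi'\in W}c_\chi\ov{c_{\chi'}}\,G_N(\chi\ov{\chi'}).
\]
Suppose that $b_n\lesssim 1$ and $|\sum_{n\leq N}b_n\chi(n)|\geq N^\sigma$ for all $\chi\in W$. Summing over $\chi$ and applying Cauchy's inequality in $n$, we obtain
\begin{equation}\label{Dual}
R^2N^{2\sigma-1}\lesssim\cG(W).
\end{equation}
Hal\'asz's method consists in taking absolute values in $\cG(W)$. If $H^7\leq Q^2$, then Lemma \ref{Reflect} and Proposition \ref{Short} with $j=4$ give
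\[
\cG(W)\lesssim RN+R\sqrt{Ns(H)}\lesssim RN+R^2\sqrt N\big(1+Q\sqrt H/R\big)^{1/8}.
\]
Together with \eqref{Dual} this yields
\begin{equation}\label{Halasz}
R\lesssim N^{2-2\sigma}+Q^2N^{23/2-16\sigma}\qquad(Q^{12/7}\leq N\leq Q^2,\ \sigma\geq 0.76).
\end{equation}

In the next two propositions we assume that $H\leq Q^{1/4}$, and that the set $\cQ$ of conductors occurring in $W$ lies in $(Q/2,Q]$. Let $W_q$ be the set of characters in $W$ of conductor $q$, and suppose that $|W_q|\leq B$ for all $q$. Let $R_d$ be the number of characters in $W$ whose conductor is divisible by $d$, so that $\sum_d R_d\lesssim R$. By a {\em pair} we mean two characters $\chi,\chi'$ in the same set $W_q$, possibly equal. Its {\em quotient} is the primitive character $\psi$ inducing $\chi\ov{\chi'}$. The conductor of $\psi$ is denoted by $f$, and it divides $q$. The {\em powerful part} of $q$ is the product of the prime powers $p^a\|q$ with $a\geq 2$.

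\begin{Prop}\label{Rank}
Suppose that $B\leq Q^{1/3}$, and that all $q\in\cQ$ have the same powerful part $m$. Then
\[
\cG(W)\lesssim RN+RQ^2\Big(\frac{B}{m^2H^{7/8}}+\frac{B^{9/4}}{m^{7/4}Q^{1/4}H}\Big)^{1/4}.
\]
\end{Prop}
{\em Proof:}
Let $\chi,\chi'\in W$ have conductors $q=dr$ and $q'=dr'$, where $d=(q,q')$. Then $m|d$, and $d,r,r'$ are pairwise coprime. Write $\chi=\xi\lambda$ and $\chi'=\xi'\lambda'$, where $\xi,\xi'$ are characters modulo $d$, and $\lambda,\lambda'$ are primitive modulo $r,r'$. We apply Poisson summation modulo $drr'$, writing the residues as $urr'+vdr'+v'dr$. The sums over $v$ and $v'$ are Gauss sums, and we obtain
\begin{multline*}
G_N(\chi\ov{\chi'})=\frac{N}{\sqrt{qq'}}\,\alpha_\chi\ov{\beta_{\chi'}}\,\chi(r')\ov{\chi'}(r)\\
\times\sum_{h\in\Z}\hat w\Big(\frac{hN}{drr'}\Big)\sum_{u\bmod d}e\Big(\frac{uh}{d}\Big)\,
\xi(u)\ov\lambda(h)\,\ov{\xi'}(u)\lambda'(h).
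\end{multline*}
Here $\alpha_\chi=\xi(r)\lambda(d)\tau(\lambda)/\sqrt r$ and $\ov{\beta_{\chi'}}=\ov{\xi'}(r')\ov{\lambda'}(d)\tau(\ov{\lambda'})/\sqrt{r'}$ have modulus $1$. The term $h=0$ vanishes unless $\chi=\chi'$, and contributes $O(RN)$ to $\cG(W)$. In the other terms $1\leq|h|\leq H/d$.

For fixed $d$ we may drop the condition $(r,r')=1$, since otherwise $\chi(r')=0$. We treat the two signs of $h$ separately, and we separate the variables in $\hat w$ by Mellin inversion on the line $\Re s=1/\log Q$. Let $\mathbf v_\chi$ be the vector with entries $\xi(u)\ov\lambda(h)$, indexed by $u\bmod d$ and $1\leq h\leq H/d$. We arrive at
\begin{equation}\label{Sd}
\cG(W)\lesssim RN+\frac NQ\sum_{m|d,\ d\leq H}\max|S_d|,\qquad
S_d=\sum_{dr,\,dr'\in\cQ}\langle\mathbf a_r(r'),\mathbf b_{r'}(r)\rangle,
\end{equation}
where
\[
\mathbf a_r(y)=\sum_{\chi\in W_{dr}}\alpha_\chi\chi(y)\mathbf v_\chi,\qquad
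\mathbf b_r(y)=\Omega\sum_{\chi\in W_{dr}}\beta_\chi\chi(y)\mathbf v_\chi.
\]
The maximum is over all coefficients with $|\alpha_\chi|,|\beta_\chi|\leq 1$ and all diagonal matrices $\Omega$ with entries of modulus at most $1$.

Fix $r'$ and $h$. The substitution $u\mapsto u/r$ removes $r$ from the characters modulo $d$, and $r\leq Q/d$ runs through at most two complete residue systems modulo $r'$. So the orthogonality of characters gives
\[
\sum_{r,r'}\|\mathbf b_{r'}(r)\|^2\ll QHR_d/d.
\]
For fixed $r'$, all vectors $\mathbf b_{r'}(r)$ lie in one space of dimension at most $|W_{dr'}|$. Let $P_{r'}$ be the orthogonal projection to this space, and put $\Gamma(y)=\sum_r\mathbf a_r(y)\mathbf a_r(y)^*$. Using the Hilbert--Schmidt norm for matrices, we have
\[
\sum_r\|P_{r'}\mathbf a_r(r')\|^2=\operatorname{tr}\big(P_{r'}\Gamma(r')\big)\leq|W_{dr'}|^{1/2}\|\Gamma(r')\|.
\]
Two applications of Cauchy's inequality now give
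\begin{equation}\label{SE}
|S_d|^4\ll\Big(\frac{QHR_d}{d}\Big)^2R_d\,E,\qquad E=\sum_{y\in\Z}w(yd/Q)\|\Gamma(y)\|^2.
\end{equation}

It remains to estimate $E$. We have
\[
\Gamma(y)=\sum_{(\chi,\chi')}\alpha_\chi\ov{\alpha_{\chi'}}\,\chi\ov{\chi'}(y)\,\mathbf v_\chi\mathbf v_{\chi'}^*,
\]
summed over the pairs whose modulus is divisible by $d$. Let $n(\psi)$ be the number of these pairs with quotient $\psi$. We divide the pairs into $O(\log^2Q)$ classes, in each of which $f\sim F$ and $n(\psi)\sim\nu$. By the triangle inequality it suffices to treat one class. Let $\Psi$ be its set of quotients. A pair is determined by its quotient and either one of its members, and $f$ divides its modulus. Hence
\begin{equation}\label{nu}
\nu\ll BQ/F,\qquad \nu|\Psi|\lesssim R_d\min(B,F).
\end{equation}
Put $Y(\chi_1,\chi_2)=|\langle\mathbf v_{\chi_1},\mathbf v_{\chi_2}\rangle|$. Expanding the square, we see that the class contributes at most
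\begin{equation}\label{Quad}
\sum_{(\chi_1,\chi_1'),\,(\chi_2,\chi_2')}Y(\chi_1,\chi_2)\,Y(\chi_1',\chi_2')\,
\big|G_{Q/d}(\chi_1\ov{\chi_1'}\,\ov{\chi_2}\chi_2')\big|.
\end{equation}
Now $Y(\chi_1,\chi_2)=0$ unless $\xi_1=\xi_2$, in which case it is at most $d\,|\sum_{h\leq H/d}\lambda_1\ov{\lambda_2}(h)|$. Take any set of $n$ of our characters, and split it according to $\xi$. In each part the characters $\lambda$ are distinct and primitive. By \eqref{Major}, Proposition \ref{Short} with $j=4$, $X=Q^2$, and Lemma \ref{Double} with $F=Q\geq H^2$, the sums over $\chi_1,\chi_2$ in this set satisfy
\begin{equation}\label{Y}
\sum Y^2\lesssim dH\big(n^2+n^{7/4}Q^{1/4}H^{1/8}\big),\qquad
\sum Y^4\lesssim d^2H^2\big(n^2+n^{5/4}Q\big).
\end{equation}

Consider first the terms of \eqref{Quad} in which the two quotients are equal. Here we use $G_{Q/d}\ll Q/d$ and $2YY'\leq Y^2+Y'^2$. We then apply \eqref{Y} to the first members and to the second members of the pairs with a given quotient. By \eqref{nu} and $\min(B,F)\leq B^{1/4}F^{3/4}$, these terms contribute
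\[
\lesssim QH|\Psi|\big(\nu^2+\nu^{7/4}Q^{1/4}H^{1/8}\big)\lesssim Q^2H^{9/8}BR_d.
\]

Now let the quotients $\psi_1,\psi_2$ be different. Then $\eta=\psi_1\ov{\psi_2}$ is nonprincipal to a modulus at most $F^2$. If $q_1,q_2$ are the moduli of the two pairs, M\"obius inversion and Lemma \ref{Reflect} give
\[
\big|G_{Q/d}(\chi_1\ov{\chi_1'}\,\ov{\chi_2}\chi_2')\big|\leq\sum_{l|q_1q_2}|G_{Q/(dl)}(\eta)|
\lesssim(Q/d)^{1/2}Z_K(\eta),\qquad K=FQ^\epsilon.
\]
Indeed, one of the two conditions of that lemma holds for every length. Note that $R_d\leq BQ/d\leq Q^{4/3}$, so that $R_d^2\leq R_d^{5/4}Q$. Summing over all choices of two pairs, we get from \eqref{Prod}, Lemma \ref{Double}, \eqref{nu} and \eqref{Y} that
\begin{gather*}
\sum Z_K(\eta)^2\lesssim\nu^2\big(|\Psi|^2+|\Psi|^{5/4}F\big)\lesssim B^2R_d^{5/4}Q,\\
\sum Y(\chi_1,\chi_2)^2Y(\chi_1',\chi_2')^2\leq B^2\sum_{\chi_1,\chi_2}Y(\chi_1,\chi_2)^4
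\lesssim B^2d^2H^2R_d^{5/4}Q.
\end{gather*}
By Cauchy's inequality these terms therefore contribute
\[
\lesssim d^{1/2}Q^{3/2}HB^2R_d^{5/4}\leq d^{1/4}Q^{7/4}HB^{9/4}R_d.
\]
Inserting both bounds into \eqref{SE}, we obtain
\[
|S_d|\lesssim QHR_d\Big(\frac{B}{d^2H^{7/8}}+\frac{B^{9/4}}{d^{7/4}Q^{1/4}H}\Big)^{1/4}.
\]
Since $d\geq m$ and $NH=Q^2$, the claim follows from \eqref{Sd}. \qed

\begin{Prop}\label{Sparse}
Suppose that $R\geq Q$, that $|\cQ|=\delta Q$, and that $|W_q|\sim B$ for all $q\in\cQ$. Suppose also that $N=M^2$ and $|D(\chi)|\geq M^\sigma$ for all $\chi\in W$. Then
\[
\Big(\frac{\cG(W)}{RQ^2}\Big)^2\lesssim\delta^2+\Big(\frac{R}{QH}\Big)^{1/2}
+\frac{M^{2-2\sigma}(RQ)^{1/3}}{QH}+\frac{M^{1-2\sigma}R^{1/2}}{H}.
\]
\end{Prop}
{\em Proof:}
We have $\sum_\chi c_\chi\chi(n)=\sum g(a/q)e(an/q)$, summed over reduced fractions modulo $1$ with $q\in\cQ$, where $g(a/q)=\sum_{\chi\in W_q}c_\chi\ov\chi(a)/\tau(\ov\chi)$. After Poisson summation, only fractions $a/q$ and $a'/y$ at distance at most $1/N$ interact. Put $h=ay-a'q$. Then $|h|\leq H$, and $h=0$ forces $y=q$. Using $2|gg'|\leq|g|^2+|g'|^2$ and $\sum|g|^2\leq R$, we get
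\[
\cG(W)\ll RN+N\sum_{a/q}|g(a/q)|^2\,\#\{(y,h):y\in\cQ,\ 1\leq|h|\leq H,\ ay\equiv h\bmod q\}.
\]
If $(y,q)=d$, then $(h,q)=d$, and $a$ lies in a fixed class modulo $q/d$. We expand $|g|^2$ as a sum over pairs and sum over $a$ first. The sum of $\ov\chi\chi'(a)$ over this class vanishes unless $f$ divides $q/d$. In that case it equals $\psi(y/d)\ov\psi(h/d)\varphi(q)/\varphi(q/d)$. Hence
\[
\cG(W)\ll RN+\frac NQ\sum_{q\in\cQ}\ \sum_{d|q}d\sum_{\substack{\chi,\chi'\in W_q\\ df|q}}
\Big|\sum_{\substack{y\in\cQ\\ (y,q)=d}}\psi(y/d)\Big|\,|J|,\qquad
J=\sum_{\substack{h\leq H/d\\ (h,q/d)=1}}\psi(h).
\]
The terms $\chi=\chi'$ contribute $O(\delta RQ^2)$. In the others we bound the sum over $y$ by M\"obius inversion, obtaining the sum of $|P_l(\psi)|$ over $l$ with $d|l|q$, where
\[
P_l(\psi)=\sum_{y\in\cQ,\ l|y}\psi(y/l).
\]
This sum has $O(R_l/B)$ terms. Fix $d$, $l$ and a power of two $F$ with $2\leq F\leq 2Q/d$. Let $\sum'$ run over the pairs with $l|q$, $df|q$ and $f\sim F$. There are at most $BR_l$ such pairs, and each quotient occurs $O(BQ/(dF))$ times. The large sieve gives
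\[
\sum_{f\sim F}\ \sideset{}{^*}\sum_{\psi\bmod f}|P_l(\psi)|^2\ll(F^2+Q)\frac{R_l}{B},\qquad
\sum_{f\sim F}\ \sideset{}{^*}\sum_{\psi\bmod f}|P_l(\psi)|^4\lesssim\Big(\frac{QR_l}{dB}\Big)^2.
\]
Using the first bound directly, or the second with Cauchy's inequality, we find that
\begin{equation}\label{XF}
\sideset{}{'}\sum|P_l(\psi)|^2\lesssim\frac{QR_l}{d}X_F,\qquad
X_F=\min\Big(F+\frac QF,\ \Big(\frac{RQ}{F}\Big)^{1/2}\Big).
\end{equation}
We claim that
\begin{equation}\label{YF}
\sideset{}{'}\sum|J|^2\lesssim\frac{HR_l}{d}Y_F,\qquad
Y_F=\begin{cases}F^{3/2}&\text{if }F\leq H,\\ B_F+(FH)^{1/2}&\text{if }F>H,\end{cases}
\end{equation}
where $B_F=\min(F,\ M^{2-2\sigma}+FM^{1-2\sigma})$.

If $F\leq H$, we use that there are $\lesssim R_lF$ pairs. We also have $|J|\leq H/d$, and $J\lesssim\sqrt F$ by the P\'olya--Vinogradov inequality. This gives \eqref{YF}.

If $F>H$, fix $q$ and $f|q$, and split $W_q$ into its intersections with the cosets of the group of characters modulo $f$. Each intersection has the form $\chi_0C$, where $\chi_0\in W_q$ and $C$ is a set of characters modulo $f$. Orthogonality gives $\sum_{\eta\bmod f}|D(\chi_0\eta)|^2\leq(M+f)M$, so that $|C|\leq B_F$. By \eqref{Major} and Proposition \ref{Short} with $j=1$, the pairs in $\chi_0C$ with a quotient of conductor $f$ contribute
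\[
\leq\frac Hd\,s_C(H)\lesssim\frac Hd|C|\big(B_F+(FH)^{1/2}\big).
\]
Summing over the cosets, $f$ and $q$, we get \eqref{YF} again.

We combine \eqref{XF} and \eqref{YF} by Cauchy's inequality and sum over $d$, $l$ and $F$. This gives
\[
\Big(\frac{\cG(W)}{RQ^2}\Big)^2\lesssim\frac1{H^2}+\delta^2+\max_F\frac{X_FY_F}{QH}.
\]
For $F\leq H$ we have $X_FY_F\ll QH^{1/2}$. For all $F$ we have $X_F(FH)^{1/2}\leq(RQH)^{1/2}$. If $F\leq\sqrt Q$, then $X_FB_F\ll Q$. If $F>\sqrt Q$, then $X_F\ll(RQ)^{1/3}$ and $FX_F\ll QR^{1/2}$, which bounds the two parts of $X_FB_F$. Since $R\geq Q$, the proposition follows. \qed

We can now prove Theorem \ref{Large}. By the large sieve, the characters of conductor at most $M$ contribute $\lesssim M^{4-4\sigma}$. This is at most $Q$ if $\sigma\geq 3/4$, and at most the second term of the theorem otherwise. Since our bound increases with $Q$, dyadic subdivision allows us to assume that the characters form a set $W$ with $\cQ\subseteq(Q/2,Q]$ and $|W_q|\sim B$ for all $q\in\cQ$. We may also assume that $R\geq Q$. Put
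\[
N=M^2,\qquad H=Q^2/N\leq Q^{1/4},\qquad |\cQ|=\delta Q,\qquad \kappa=RM^{4\sigma-2}/Q^2.
\]
Then $\kappa\lesssim 1$ by \eqref{LS}, and $\kappa\lesssim\cG(W)/(RQ^2)$ by \eqref{Dual} applied to $D^2$. We shall show that one of the inequalities
\begin{equation}\label{Three}
\kappa^5\lesssim\frac{R}{QH^{7/8}},\qquad
\kappa^{27}\lesssim\frac{R^9}{Q^{10}H^4},\qquad
\kappa^{15}\lesssim\frac{R^5}{Q^4H^9}
\end{equation}
holds. Solved for $R$, they give the last three terms of the theorem.

Apply Proposition \ref{Sparse}, and substitute $M^{1-2\sigma}=(R/\kappa)^{1/2}/Q$ and $M=Q/\sqrt H$. If its second or fourth term dominates, then $\kappa^4\lesssim R/(QH)$ or $\kappa^{5/2}\lesssim R/(QH)$. As $\kappa\lesssim 1$, either bound implies the first inequality in \eqref{Three}. If its third term dominates, we get the third inequality. So we may suppose that $\kappa\lesssim\delta$. Since $R\asymp\delta BQ$, this means that
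\[
B\lesssim R/(\kappa Q).
\]
If $B>Q^{1/3}$, then $\kappa^{27}\lesssim\kappa^9\lesssim R^9Q^{-12}$, and the second inequality in \eqref{Three} holds.

Suppose that $B\leq Q^{1/3}$. The sum of $m^{-1/2}$ over the powerful numbers $m\leq Q$ is $O(\log Q)$. So there is some $m$ such that the set $W'$ of characters in $W$ whose conductor has powerful part $m$ satisfies $|W'|\gtrsim R/\sqrt m$. As $|W'|\leq BQ/m$, we have $\sqrt m\lesssim 1/\delta\lesssim 1/\kappa$. Applying \eqref{Dual} and Proposition \ref{Rank} to $W'$, we obtain
\[
\kappa^4\lesssim\frac{m^2}{H^4}+\frac{B}{H^{7/8}}+\frac{m^{1/4}B^{9/4}}{Q^{1/4}H}.
\]
We insert the bounds for $m$ and $B$. If the first term dominates, then $\kappa^2\lesssim 1/H$, which implies the first inequality in \eqref{Three} because $R\geq Q$. The other two terms give the first and the second inequality, respectively. This proves Theorem \ref{Large}.

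To prove Theorem \ref{Density} we use the standard method of detecting zeros, see \cite[Chapter 12]{Mon}. Renaming $QT$ as $Q$, we have to show that
\[
\cN(\sigma,Q/T,T)\lesssim TQ^{\frac{22}5(1-\sigma)}.
\]
Fix a small $\epsilon>0$. The trivial bound suffices unless $\sigma\geq 1/2+\epsilon$, and the zeta function contributes $\lesssim T$. Cover the rectangle containing the zeros by $\lesssim T$ squares of side $1/\log Q$. Each $L$-function has $O(\log Q)$ zeros in such a square. It therefore suffices to bound the number of nonprincipal $\chi$ with a zero $\rho=\beta+i\gamma$ in a given square. Let $s_0$ be its lower left corner, where $\Re s_0\geq\sigma$.

Put $A(s,\chi)=\sum_{n\leq Q^\epsilon}\mu(n)\chi(n)n^{-s}$ and $L(s,\chi)A(s,\chi)=\sum b_n\chi(n)n^{-s}$. Then $b_1=1$, $b_n=0$ for $1<n\leq Q^\epsilon$, and $|b_n|$ is bounded by the divisor function. Since $L(\rho,\chi)=0$, we have
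\[
\sum_{n\geq 1}b_n\chi(n)n^{-\rho}e^{-n/\sqrt Q}
=\frac1{2\pi i}\int_{(1/2-\beta)}L(\rho+z,\chi)A(\rho+z,\chi)Q^{z/2}\Gamma(z)\,dz.
\]
If the right-hand side has modulus at least $1/2$, then
\[
\int_{-\infty}^\infty|L(\tfrac12+it,\chi)|e^{-|t-\Im s_0|}\,dt\gg Q^{(\sigma-1/2-\epsilon)/2}.
\]
The approximate functional equation expresses $L(\frac12+it,\chi)$ by sums of length $(q(1+|t|))^{1/2+o(1)}$. The large sieve, applied to their fourth powers, gives
\[
\sum_{q\leq Q/T}\ \sideset{}{^*}\sum_{\chi\bmod q}|L(\tfrac12+it,\chi)|^8\lesssim Q^2(1+|t|/T)^3.
\]
By H\"older's inequality there are $\lesssim Q^{4(1-\sigma)+4\epsilon}$ such characters, which is acceptable.

For the other characters, some block $n\sim N_0$ with $Q^\epsilon\leq N_0\leq\sqrt Q\log^2Q$ contributes $\gg 1/\log Q$ in modulus to the left-hand side. We expand $n^{-\rho}$ in its Taylor series at $s_0$, of which only the first $\log Q$ terms matter. After distributing the characters into $O(\log^2Q)$ sets, we have on each set
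\[
\Big|\sum_{n\leq N_0}a_n\chi(n)\Big|\gtrsim N_0^\sigma,
\]
where $N_0$ and the coefficients $|a_n|\leq 1$ do not depend on $\chi$. Let $R$ be the size of such a set. Factors $Q^{o(1)}$ in the coefficients or in the lower bound change $\sigma$ only by $o(1)$, and we suppress them. We need to show that $R\lesssim Q^{22(1-\sigma)/5}$.

Let $k$ be maximal with $N=N_0^k\leq Q^{11/5}$. Then $4\leq k\ll 1/\epsilon$ and $N\geq Q^{44/25}$. If $k\geq 5$, then even $N\geq Q^{11/6}$. The large sieve applied to the $k$-th power of our sum gives
\[
R\lesssim N^{2-2\sigma}+Q^2N^{1-2\sigma}.
\]
The first term is always acceptable, so we may assume that $N\leq Q^2$. The second term is acceptable if $\sigma\leq 8/11$, and also if $\sigma\leq 17/22$ and $N\geq Q^{11/6}$. For $\sigma\geq 17/22$ we use \eqref{Halasz} instead, noting that in this range
\[
2+\tfrac{44}{25}\big(\tfrac{23}2-16\sigma\big)\leq\tfrac{22}5(1-\sigma).
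\]
There remains the case $k=4$, $8/11\leq\sigma\leq 17/22$, $Q^{44/25}\leq N\leq Q^{11/6}$. Here we apply Theorem \ref{Large} to the square of our sum, which has length $M=N_0^2\in[Q^{22/25},Q^{11/12}]$. The second and third terms of that theorem decrease with $M$, and the fourth increases. So its four terms are at most $Q$ raised to the powers
\[
1,\qquad\tfrac{1759}{400}-\tfrac{22}5\sigma,\qquad\tfrac{1132}{225}-\tfrac{132}{25}\sigma,\qquad\tfrac{26}5-\tfrac{11}2\sigma.
\]
Each of these is at most $\frac{22}5(1-\sigma)$ for $8/11\leq\sigma\leq 17/22$. This proves Theorem \ref{Density}.

Finally we prove Corollary \ref{Primes}. Put $U=x^\alpha$, where $0<\alpha\leq\theta/2$ is chosen below. Let $g$ be a smooth function with values in $[0,1]$, supported in $[x/U,x]$, equal to $1$ on $[2x/U,x-x/U]$, and satisfying $g^{(j)}\ll_j(U/x)^j$. The difference between $\pi(x,\chi)$ and
\[
\Pi(\chi)=\sum_n\frac{\Lambda(n)}{\log n}g(n)\chi(n)
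\]
is a character sum with $O(x/U)$ bounded coefficients. By the large sieve, its square sums to $O(x^2/U)$ over our characters.

The Mellin transform of $g(u)/\log u$ is $\ll_j x^{\Re s}\min\big(\log x,(U/|s|)^j\big)$ for $0\leq\Re s\leq 1$. So the explicit formula gives
\[
\Pi(\chi)\ll\log x\,\Big(1+\sum_{|\gamma|\leq U^2}x^\beta\Big).
\]
For the characters in question all these zeros satisfy $\beta\leq 1-\theta$. We have $Q^{11/5}\leq x^{1-\epsilon'}$ for some $\epsilon'>0$ depending on $\epsilon$. Cauchy's inequality and Theorem \ref{Density} now yield
\[
\sum_\chi|\Pi(\chi)|^2\ll x^{2+o(1)}U^9\max_{1/2\leq\sigma\leq 1-\theta}\Big(\frac{Q^{11/5}}{x}\Big)^{2(1-\sigma)}
\leq x^{2-2\theta\epsilon'+9\alpha+o(1)}.
\]
The choice $\alpha=\theta\epsilon'/10$ completes the proof.

\end{document}
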